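\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Pic}{\mathsf{Pic}}
\newcommand{\Spec}{\mathsf{Spec}\,}
\newcommand{\gr}{\mathsf{gr}\,}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\sut}{\mathsf{SU}(2)}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}
\title[Ergodic groups of Dehn twists]
{Two Dehn twists act ergodically on the character variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

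\begin{abstract}
Let $S$ be a closed oriented surface of genus at least two and $K$ a
simply connected compact Lie group. A group of mapping classes which
contains a multitwist is ergodic on $\Hom(\pi_1S,K)/K$, unless it
preserves a multicurve. In particular, two Dehn twists suffice.
\end{abstract}
\maketitle

\section*{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$ with fundamental
group $\pi$, and let $K\neq1$ be a compact, connected, simply connected
Lie group. The mapping class group $\Mod(S)$ preserves the finite
symplectic measure on the {\em character variety\/} $X_K=\Hom(\pi,K)/K$.
It acts ergodically, by Goldman~\cite{Erg} for $\sut$ and by Pickrell and
Xia~\cite{PX} in general. Which subgroups are still ergodic?

A {\em multicurve\/} is a nonempty set of disjoint, essential, pairwise
non-isotopic simple closed curves. A {\em multitwist\/} is a product of
nonzero powers of the Dehn twists about the curves of a multicurve. A
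subgroup preserving a multicurve has invariant trace functions. We show
that, in the presence of one multitwist, there is no other obstruction.

\begin{theorem*}
Suppose that $\Gamma\subset\Mod(S)$ contains a multitwist. Then $\Gamma$
is ergodic on $X_K$ if and only if it preserves no multicurve.
\end{theorem*}

Ergodicity was known for certain large subgroups: the Johnson kernel when
$K=\sut$ (Funar and March\'e~\cite{FM}) and the Torelli group
(Bouilly~\cite{Bou}). Katzarkov, Pantev and Simpson~\cite{KPS} raised the
problem of finding Zariski dense orbits for the monodromy group of a
Lefschetz pencil. Banerjee~\cite{Ban} recently proved ergodicity for
pencils in linear systems $|kD|$ with $k\ge7$, for all semisimple $K$.

Groups generated by twists about filling curves were studied by
Saadi~\cite{Saa}. He found invariant rational functions for some of them,
on the $\sut$-{\em representation\/} variety in genus two and on the
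character variety of a nonorientable surface. The Theorem shows that this
never happens on $X_K$. For Veech groups, compare Forni, Goldman, Lawton
and Matheus~\cite{FGLM}.

\begin{corollary*}
The following groups are ergodic and weak-mixing on $X_K$, and have a
Zariski dense orbit in the complex character variety:
\begin{enumerate}
\item the group generated by nonzero powers of the Dehn twists about two
curves which fill $S$;
\item the affine group of any Veech surface of genus $g$;
\item the monodromy group of any smooth family of genus $g$ curves over a
quasiprojective curve, if some fiber at infinity has singular stable
reduction. This includes every Lefschetz pencil of genus $g$ with an
essential vanishing cycle.
\end{enumerate}
\end{corollary*}

To our knowledge, (1) and (2) are new even for $\sut$. We say nothing
about subgroups without multitwists, such as those generated by one
pseudo-Anosov class.

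We follow the plan of Goldman's proof that $\mathsf{Out}(F_n)$ is ergodic
on the $\sut$-character variety~\cite{Out}. An automorphism rotates a
family of tori through generically irrational angles, so an invariant
function is invariant under a flow. One then shows that the flows connect
almost all points. In \cite{Out} this is done in trace coordinates, and
Goldman and Xia~\cite{GX} do it by finding enough curves for the twist
vector fields to span. Two curves give too few vector fields, and their
brackets cannot be computed explicitly. We show instead that a failure of
transitivity would produce an invariant polynomial (\S3), and we exclude
invariant polynomials by a maximum principle at infinity (\S2).

For $\SL(2,\C)$ the result of \S2 also follows from the multicurve basis
of the coordinate ring~\cite{CM}. The absence of invariant hypersurfaces
is an analogue of a theorem of Cantat and Loray on cubic
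surfaces~\cite{CL}. The degeneration in \S2 is Popov's~\cite{Pop}, which
Manon~\cite{Man} applied to character varieties of free groups.

\section{Ergodic theory of the twist flows}

Let $G$ be the complexification of $K$, with Lie algebra $\g$, maximal
torus $T$, Weyl group $W$ and rank $r$. Let $V_1,\dots,V_r$ be the
fundamental representations, with highest weights $\omega_i$ and
characters $\chi_i$, and put $\chi=(\chi_1,\dots,\chi_r)$. By
Steinberg~\cite{St}, $\chi$ is a submersion at regular elements. The
regular elements of a fiber of $\chi$ form one conjugacy class, whose
complement has codimension at least two in the fiber. The centralizer of
a regular semisimple element is a maximal torus.

The variety $\RR=\Hom(\pi,G)$ is irreducible~\cite{Li}. It is a normal
complete intersection of dimension $d=(2g-1)\dim G$~\cite{HSS}. Its
smooth points are the representations with finite centralizer. The
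unitary ones form a totally real manifold $\RR_K^\circ$ of real dimension
$d$, which is connected~\cite{Ram}. The symplectic measure lies in the
image of the Lebesgue class of $\RR_K^\circ$. Thus proper subvarieties of
$\RR$ give null sets.

Let $a$ be an essential simple closed curve. A representation $\rho$ can
be cut along $a$ and reglued by any $z$ centralizing $\rho(a)$. Fix a
splitting of $\pi$ along $a$, and call the resulting representation
$z\cdot\rho$. The Dehn twist about $a$ acts by
\[
\tau_a(\rho)=\rho(a)\cdot\rho .
\]
The gradient $F(x)\in\g$ of a regular class function centralizes $x$, and
$\exp\big(tF(\rho(a))\big)\cdot\rho$ is the corresponding {\em twist
flow.} Its generator is an algebraic vector field on $\RR$. When
$\rho(a)$ is regular semisimple, these flows sweep out all the
$z\cdot\rho$. Class functions which are real on $K$ give Hamiltonian
flows on $X_K$~\cite{Inv}.

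The first lemma is Goldman's rotation argument.

\begin{lemma}\label{lem:rot}
Let $\tau=\prod_{j=1}^s\tau_{a_j}^{n_j}$ be a multitwist. Every
$\tau$-invariant $f\in L^2(X_K)$ is invariant under the twist flows along
each $a_j$.
\end{lemma}

\begin{proof}
We first check that $\rho\mapsto\big(\chi(\rho(a_j))\big)_j$ is a
dominant map $\RR\to\C^{rs}$. Compose a Fuchsian representation with a
principal homomorphism $\SL(2,\C)\to G$. Each $a_j$ then has regular
semisimple image, and each component of $S-\bigcup a_j$ has finite
centralizer. By duality $H^2(S,\bigcup a_j;\g)=0$, so
$H^1(S;\g)\to\bigoplus H^1(a_j;\g)$ is onto. Thus the map is a submersion
at this point.

Hence almost every unitary $\rho$ has all $\rho(a_j)$ regular.
Conjugating $\rho(a_j)$ into the fundamental alcove identifies its
centralizer with $T\cap K$. So twisting defines a measure-preserving
action of $(T\cap K)^s$ on a conull subset of $X_K$. On the orbit of
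$[\rho]$, the multitwist is translation by
$t(\rho)=\big(\rho(a_j)^{n_j}\big)_j$. By dominance, a nontrivial
character $k$ of the torus satisfies $k(t(\rho))\ne1$ almost everywhere.
The Fourier components of $f$ satisfy $k(t(\rho))f_k=f_k$, so $f_k=0$ for
every nontrivial $k$.
\end{proof}

{\em Until \S4, assume that $G$ is simple.} Let $\RR^\circ$ be the smooth
locus of $\RR$, except when $G=\SL(2,\C)$ and $g=2$. In this {\em
exceptional case,} let $\RR^\circ$ be the set of irreducible
representations. In both cases $\RR^\circ$ contains $\RR_K^\circ$ and is
preserved by the twist flows.

Let $a,b$ be simple closed curves which fill $S$. Let $\LL$ be the Lie
algebra generated by the twist vector fields along $a$ and $b$ and the
vector fields of conjugation. The next two sections prove:

\begin{prop}\label{prop:span}
Outside a subvariety of codimension at least two, $\LL$ spans the tangent
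spaces of $\RR^\circ$.
\end{prop}

\begin{proof}[Proof of the Theorem for simple $K$]
If $\Gamma$ preserves a multicurve $\{a_j\}$, then
$\sum_j\mathrm{Re}\,\chi_1(\rho(a_j))$ is invariant. It is nonconstant by
the dominance just proved.

Otherwise $\Gamma$, being infinite, contains a pseudo-Anosov class
$\phi$~\cite{Iv}. Let $a$ be a curve of a multitwist $\tau\in\Gamma$. For
large $n$, the curves $a$ and $b=\phi^n(a)$ fill $S$~\cite{MM}, and $b$
is a curve of the multitwist $\phi^n\tau\phi^{-n}$.

Let $f$ be a bounded measurable $\Gamma$-invariant function, pulled back
to $\RR_K^\circ$. By Lemma~\ref{lem:rot} it is invariant under the real
twist flows along $a$ and $b$, and it is invariant under conjugation. So,
as a distribution, $f$ is annihilated by the real Lie algebra which these
flows generate. The complexification of that Lie algebra is $\LL$. By
Proposition~\ref{prop:span}, $df=0$ outside a real analytic subset of
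$\RR_K^\circ$ of codimension at least two. The complement of this subset
is connected and conull, so $f$ is almost everywhere constant.
\end{proof}

\section{Invariant polynomials}

\begin{prop}\label{prop:poly}
If $f\in\C[\RR]^G$ is invariant under the twist flows along $a$ and $b$,
then $f$ is constant.
\end{prop}

We shall see that $f$ is a polynomial in the restriction of $\rho$ to
$S-a$, and also in its restriction to $S-b$. When the first restriction
goes to infinity generically, the second can be kept bounded. So $f$ has
no poles at infinity.

\subsection{Cutting along a curve}

Let $\Theta$ be a spine of $S-a$, with edge set $E$ and vertex set $I$.
It has two components if $a$ separates. A {\em labeling\/} is a point
$(g_e)\in G^E$, with the convention that reversing an edge inverts its
label. The gauge group $G^I$ acts on labelings. The ring
\[
R=\C[G^E]^{G^I}
\]
is the coordinate ring of the character variety of $S-a$.

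Let $A^+,A^-\in G$ be the holonomies of the two boundary paths of
$\Theta$, both oriented like $a$. Up to gauge, a representation of $\pi$
is a labeling together with an element $v\in G$ such that
$vA^+v^{-1}=A^-$. Twisting multiplies $v$ by an element centralizing
$A^+$.

\begin{lemma}\label{lem:descent}
If $f\in\C[\RR]^G$ is invariant under the twist flows along $a$, then
there is $f_a\in R$ such that $f(\rho)=f_a(\rho|_{S-a})$.
\end{lemma}

\begin{proof}
Let $M\subset G^E$ be the subscheme defined by the $r$ equations
$\chi(A^+)=\chi(A^-)$. Let $M^\circ\subset M$ be the open set where
$A^\pm$ are regular and each component of $\Theta$ has finite
centralizer. We claim that $M-M^\circ$ has codimension at least $r+2$ in
$G^E$.

Where the centralizers are finite, the duality argument of
Lemma~\ref{lem:rot} shows that the map
\[
\big((g_e),h_+,h_-\big)\longmapsto
\big(h_+A^+h_+^{-1},\,h_-A^-h_-^{-1}\big)
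\]
is a submersion to $G\times G$. On that locus the claim follows from
Steinberg's results, and so does the smoothness of $M^\circ$.

A representation with infinite centralizer fixes a nonzero semisimple or
nilpotent element of $\g$. There are finitely many conjugacy classes of
centralizers of such elements, and each has codimension at least $2r$ in
$G$. So for a free group of rank $n$ these representations have
codimension at least $2r(n-1)$. This is at least $r+2$ unless $r=1$ and
$n=2$. In that case $a$ bounds a one-holed torus with abelian holonomy.
Then $\chi$ of the other boundary holonomy must equal $\chi(1)$, which is
one further condition. The claim follows. In particular $M$ is a complete
intersection which is smooth in codimension one, so it is normal.

Over $M^\circ$, forgetting $v$ is a smooth surjective map, since $A^+$
and $A^-$ are regular with the same $\chi$. The function $f$ is constant
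on the fibers over the dense set where $A^+$ is regular semisimple. Hence
it descends to $M^\circ$. Extend it to $M$ by normality, then to $G^E$,
and average over $G^I$. The resulting $f_a$ agrees with $f$ on a dense
subset of $\RR$, hence everywhere.
\end{proof}

\subsection{A degree adapted to the second curve}

Put $a$ and $b$ in minimal position, with $m$ points of intersection. The
cell decomposition dual to $a\cup b$ has one square for each of these
points. Call an edge {\em horizontal\/} if it crosses $b$ and {\em
vertical\/} if it crosses $a$. The horizontal edges form a spine of
$S-a$, and the vertical edges form a spine of $S-b$. The squares line up
along $a$ in one cylinder, whose two boundary paths each consist of $m$
horizontal edges.

From now on $\Theta$ is the horizontal graph with its vertices of valence
two erased. All its vertices have valence at least three. Each $e\in E$
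consists of some number $n_e\ge1$ of horizontal edges.

Let $H$ be the sum of the positive coroots, and put
$d_i=\langle\omega_i,H\rangle>0$. Dual representations have the same
value of $\langle\lambda,H\rangle$. By the Peter--Weyl theorem,
\[
\C[G^E]=\bigoplus_{(\lambda_e)}\ \bigotimes_{e\in E}
V_{\lambda_e}^*\otimes V_{\lambda_e}.
\]
Give this summand the {\em degree\/}
$\sum_en_e\langle\lambda_e,H\rangle$. This defines a gauge-invariant
filtration of the ring. In the associated graded ring, multiplication is
the Cartan product~\cite{Pop}, so that ring is finitely generated. Hence
so is $\gr R$, and its dimension is $D=\dim R$.

The function $\chi_i(A^\pm)$ has degree $md_i$. Let $P_i^\pm\in\gr R$ be
its leading term. To control these terms we need a fact about triples of
flags. Let $N\subset G$ be a maximal unipotent subgroup, and put
\[
\mathcal A=\C[(G/N)^3]^G=\bigoplus_{\lambda,\mu,\nu}
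(V_\lambda\otimes V_\mu\otimes V_\nu)^G .
\]
For each of the three pairs of factors and each $i$, the invariant in
$V_i\otimes V_i^*$ gives an element of $\mathcal A$. Call these the $3r$
{\em corner elements.}

\begin{lemma}\label{lem:free}
The corner elements are algebraically independent, and $\mathcal A$ is a
free module over the ring they generate.
\end{lemma}

\begin{proof}
The simple root vectors act on $\C[N]$ on the left and on the right, by
locally nilpotent derivations. For $p\neq0$, let $\epsilon(p)$ and
$\epsilon'(p)$ in $\Z_{\ge0}^r$ record the largest powers of these
derivations which do not kill $p$. Both are additive on products.

The Borel--Weil theorem realizes $V_\lambda$ as
$\{p:\epsilon(p)\le\lambda\}$. A $G$-invariant vector in
$V_\lambda\otimes V_\mu\otimes V_\nu$ is the same as an $N$-invariant
vector in $V_\lambda\otimes V_\mu$ of the appropriate weight. View the
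latter as a function of $n_1^{-1}n_2$. Up to replacing weights by their
duals, this gives an isomorphism of rings
\[
\mathcal A\cong\bigoplus_{\lambda,\mu}
\{p\in\C[N]:\epsilon(p)\le\lambda,\ \epsilon'(p)\le\mu\}.
\]
Write homogeneous elements as $(p,\lambda,\mu)$. The corner elements are
\[
(1,\omega_i,0),\qquad(1,0,\omega_i),\qquad
\big(D_i,\epsilon(D_i),\epsilon'(D_i)\big),
\]
where $D_i$ is the matrix coefficient joining the lowest and highest
weight vectors of $V_i$.

We use two properties of the dual canonical basis $\mathfrak B$ of
$\C[N]$.
\begin{itemize}
\item The kernel of each power of each of the above derivations is
spanned by a subset of $\mathfrak B$ (Kashiwara~\cite{Ka}).
\item $D_i\mathfrak B\subset\mathfrak B$, and there is
$\mathfrak B_0\subset\mathfrak B$ such that each element of $\mathfrak B$
is uniquely the product of an element of $\mathfrak B_0$ and a monomial
in the $D_i$ (Caldero~\cite{Ca}; Kimura~\cite{Ki} for all types).
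\end{itemize}
By the first, the triples $(p,\lambda,\mu)$ with $p\in\mathfrak B$,
$\epsilon(p)\le\lambda$ and $\epsilon'(p)\le\mu$ form a basis of
$\mathcal A$. By the second and additivity, each triple is uniquely a
monomial in the corner elements times some
$(p_0,\epsilon(p_0),\epsilon'(p_0))$ with $p_0\in\mathfrak B_0$.
\end{proof}

\begin{lemma}\label{lem:dim}
For each $i$, the locus in $\Spec\gr R$ defined by
\[
P_j^+=P_j^-\quad(j=1,\dots,r),\qquad P_i^+=0
\]
has dimension at most $D-r-1$.
\end{lemma}

\begin{proof}
Expand the vertices of $\Theta$ to obtain a trivalent spine. This does
not change $R$. Filter $\gr R$ further by the sum of
$\langle\lambda_e,H\rangle$ over the new edges. The resulting bigraded
ring $R'$ is a subring of a tensor product of copies of $\mathcal A$, one
for each vertex. It is cut out by requiring dual weights at the two ends
of each edge, so it is the ring of invariants of a torus.

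The trace of a product of matrices is obtained by contracting consecutive
factors. So the leading term of $P_j^\pm$ in $R'$ is a product of corner
elements, one at each corner of the corresponding boundary path. Every
corner of the spine occurs exactly once in the two boundary paths
together. Thus the $2r$ leading terms are nonconstant monomials in
pairwise disjoint sets of corner elements.

By Lemma~\ref{lem:free} they form a regular sequence in the tensor
product, and hence in its direct summand $R'$. The quotient of $R'$ by
them therefore has dimension $D-2r$. Passing to leading terms of
generators can only increase the Hilbert function of a quotient. So the
common zero set of all the $P_j^\pm$ in $\Spec\gr R$ has dimension at
most $D-2r$.

The locus in the statement is a cone. The $r-1$ further homogeneous
equations $P_j^+=0$, $j\ne i$, cut it down to that zero set. The bound
follows.
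\end{proof}

\subsection{Generic points at infinity}

Let $\OO=\C[[s]]$ and $\KK=\C((s))$, and let $u\ne0$ lie in the maximal
ideal of $\OO$.

\begin{lemma}\label{lem:bounded}
Let $(g_e)\in G(\KK)^E$ satisfy $\chi(A^+)=\chi(A^-)$. Suppose that, for
all $e$ and $i$, the matrix $u^{n_ed_i}g_e$ on $V_i$ has entries in
$\OO$, and that $u^{md_i}\chi_i(A^\pm)$ is a unit of $\OO$. Then $(g_e)$
extends to a flat labeling of the square complex in which every vertical
edge has its label in $G(\OO)$.
\end{lemma}

\begin{proof}
Each $g_e^{\pm1}$ is a factor of $A^+$ or $A^-$. Since the rescaled
traces are units, none of the matrices $u^{n_ed_i}g_e$ vanishes modulo
$s$. The Cartan decomposition gives $g_e\in G(\OO)u^{-n_eH}G(\OO)$.
Factor $g_e$ into $n_e$ elements of $G(\OO)u^{-H}G(\OO)$, and use these
to label the horizontal edges. This double coset is closed under
inversion. Reading the two boundaries of the cylinder from one vertical
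edge, we get
\[
A^+=x_1\cdots x_m,\qquad A^-=y_1\cdots y_m,\qquad
x_j,y_j\in G(\OO)u^{-H}G(\OO).
\]

The eigenvalues of $A^+$ on $V_i$ have absolute value at most
$|u|^{-md_i}$, and the trace attains this bound. So the largest
eigenvalue attains it. Over an algebraic closure, the semisimple part of
$A^+$ is therefore conjugate to some $t\in T$ with the same valuation as
$u^{-mH}$. Since $H$ is regular, $t$ is regular and $A^+$ is semisimple.
Also $t$ is the only element of its $W$-orbit with this valuation, so
$t\in T(\KK)$. By Hilbert's Theorem~90, $A^+$ is conjugate to $t$ in
$G(\KK)$. So is $A^-$, since it has the same $\chi$.

Let $o$ be the vertex of the Bruhat--Tits building with stabilizer
$G(\OO)$, and let $\ell$ be the distance from $o$ to $u^{-H}o$. The
element $t$ has translation length $m\ell$, and its set of minimal
displacement is the standard apartment. The broken geodesic
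\[
o,\ x_1o,\ x_1x_2o,\ \dots,\ A^+o
\]
has length $m\ell$. So it is a geodesic, and it lies in the apartment
translated by $A^+$. Hence there is $k_+\in G(\OO)$ with
\[
A^+=k_+tk_+^{-1},\qquad x_1\cdots x_j\,o=k_+u^{-jH}o\quad(0\le j\le m).
\]
Choose $k_-$ in the same way for $A^-$, and put
\[
v_j=(y_1\cdots y_j)^{-1}k_-k_+^{-1}(x_1\cdots x_j).
\]
Then $v_m=v_0$ and $v_{j-1}x_j=y_jv_j$, so the $v_j$ are vertical labels
making every square commute. Each $v_j$ fixes $o$, so lies in $G(\OO)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
By Lemma~\ref{lem:descent}, $f$ equals a polynomial $f_a\in R$ in the
horizontal labels, and also a polynomial $f_b$ in the vertical labels.
Let $Y$ be an irreducible component of the locus $\chi(A^+)=\chi(A^-)$ in
$\Spec R$. Then $\dim Y\ge D-r$. It suffices to show that $f_a$ is
constant on every such $Y$. For then $f$ takes finitely many values on
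the irreducible variety $\RR$.

Form the Rees algebra $\widehat R=\bigoplus_nu^nR_{\le n}$, where for the
moment $u$ is a variable. Its $\mathsf{Proj}$ is a projective
compactification of $\Spec R$ with boundary $\mathsf{Proj}(\gr R)$. Let
$\overline Y$ be the closure of $Y$. The cone over any component of its
boundary has dimension $\dim Y\ge D-r$, and satisfies $P_j^+=P_j^-$ for
all $j$. By Lemma~\ref{lem:dim}, no $P_i^\pm$ vanishes identically on it.

Suppose that $f_a$ is not constant on $Y$. Then it has a pole along a
divisor in the normalization of $\overline Y$, and this divisor lies over
a component of the boundary. Choose a formal arc crossing the divisor at
a general point. Along this arc $f_a$ has a pole, and all the $P_i^\pm$
are nonzero at its center.

Lift the arc to $\Spec\widehat R$. This variety is the quotient, by the
reductive group $G^I$, of the spectrum of the Rees algebra of $\C[G^E]$.
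Arcs lift through such a quotient after a ramified base change. We obtain
a nonzero nonunit $u\in\OO$ and a labeling $(g_e)\in G(\KK)^E$ with
$f_a((g_e))\notin\OO$.

This labeling satisfies the hypotheses of Lemma~\ref{lem:bounded}.
Indeed, the entries of $u^{n_ed_i}g_e$ on $V_i$ belong to the Rees
algebra, and $u^{md_i}\chi_i(A^\pm)$ reduces to $P_i^\pm$. Extend the
labeling as in that lemma. Then
\[
f_a((g_e))=f_b(v_1,\dots,v_m)\in\OO,
\]
a contradiction.
\end{proof}

\section{Invariant hypersurfaces}

Call a subset of $\RR^\circ$ {\em invariant\/} if it is preserved by
conjugation and by the twist flows along $a$ and $b$.

\begin{lemma}\label{lem:zero}
A nonzero regular function $f$ on $\RR^\circ$ with invariant zero set is
constant. In particular, $\RR^\circ$ has only constant units.
\end{lemma}

\begin{proof}
Since $G$ has only constant units, $f$ is $G$-invariant. It extends to
$\RR$ by normality. In the exceptional case one extends on the normal
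variety $\RR/\!/G$ instead, where the reducible characters have
codimension two.

Suppose that $\rho\in\RR^\circ$, that $f(\rho)\ne0$, and that $\rho(a)$
is regular semisimple. The function $z\mapsto f(z\cdot\rho)/f(\rho)$ has
no zeros on the torus centralizing $\rho(a)$, so it is a character. There
are only countably many weights. Hence, for a Zariski dense set of
$\rho$, this character is conjugate to one fixed weight $k$ of $T$.

The rational function $h=(f\circ\tau_a)/f$ therefore satisfies
\[
\prod_{w\in W}\big(h-(wk)(t)\big)=0,
\]
where $t\in T$ is conjugate to the semisimple part of $\rho(a)$. This is
a monic equation with regular coefficients and constant term $\pm1$. As
$\RR$ is normal, $h$ is a unit on $\RR$.

Choose a surjection of $\pi$ onto a free group $F_n$ under which $a$
survives. On $\Hom(F_n,G)=G^n\subset\RR$ the unit $h$ is constant, while
$\rho\mapsto\rho(a)$ is dominant~\cite{Bor}. So some $wk$ is constant on
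$T$, and $k$ is trivial. Thus $f$ is invariant under the twist flows
along $a$. The same holds for $b$, and Proposition~\ref{prop:poly}
applies.
\end{proof}

\begin{lemma}\label{lem:pic}
$\Pic(\RR^\circ)$ is finite.
\end{lemma}

\begin{proof}
We count points over fields $\F_q$ of large characteristic. Frobenius's
formula gives
\[
\#\RR(\F_q)=|G(\F_q)|^{2g-1}\sum_\psi\psi(1)^{2-2g},
\]
summed over the irreducible characters of $G(\F_q)$. Here
$|G(\F_q)|=q^{\dim G}\big(1+O(q^{-2})\big)$. There are $O(q^r)$
characters~\cite{FG}, and the nontrivial ones have degree at least a
constant times $q^r$~\cite{LS}. So the sum is $1+O(q^{-r(2g-3)})$.
Outside the exceptional case $r(2g-3)\ge2$, and $\RR-\RR^\circ$ has
codimension at least two.

In the exceptional case $d=9$, and the character table of $\SL(2,\F_q)$
shows that the sum is $1+q^{-1}+O(q^{-2})$. The reducible representations
have exactly one component of the maximal dimension $8$. Its parameters
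are a line, a generic character of $\pi$, and a cocycle in a space of
dimension three. By the Lang--Weil estimate they contribute
$q^8+O(q^{15/2})$ points. So in all cases
\begin{equation}\label{eq:count}
\#\RR^\circ(\F_q)=q^d+O(q^{d-3/2}).
\end{equation}

Let $Z$ be a smooth projective compactification of $\RR^\circ$ over a
number field, whose boundary consists of $n$ geometrically irreducible
divisors. Reduce modulo a good prime, and let $q$ run over the powers of
the order of the residue field. Each boundary divisor has
$q^{d-1}+O(q^{d-3/2})$ points, so
\[
\#Z(\F_q)=q^d+nq^{d-1}+O(q^{d-3/2}).
\]
By the Weil conjectures and Poincar\'e duality, $b_1(Z)=0$ and
$b_2(Z)=n$. Hence $\Pic(Z)$ is finitely generated, of rank at most $n$.
In the exact sequence
\[
0\to\C[\RR^\circ]^\times/\C^\times\to\Z^n\to\Pic(Z)\to\Pic(\RR^\circ)\to0
\]
the first group vanishes by Lemma~\ref{lem:zero}. So the last group is
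finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:span}]
By Lemma~\ref{lem:pic}, every hypersurface in $\RR^\circ$ is the zero set
of a regular function. By Lemma~\ref{lem:zero}, {\em no hypersurface is
invariant.} It follows that a rational function killed by $\LL$ is
constant, since its general level set would be an invariant hypersurface.

Let $\mathcal G$ be the group generated by conjugations and the twist
flows along $a$ and $b$. By Nagano's theorem~\cite{Na}, its orbits in
$\RR^\circ$ are immersed submanifolds whose tangent spaces are spanned by
$\LL$. Let $\delta$ be their maximal dimension. We claim that $\delta=d$.

Consider the irreducible subvarieties $Q\subset\RR\times\RR$ which
contain the diagonal, and which have a dense Zariski open subset
$Q^\circ$ of pairs lying in one $\mathcal G$-orbit in $\RR^\circ$. The
diagonal is one of them, and all have dimension at most $d+\delta$.
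Choose $Q$ of maximal dimension.

Consider the triples $(\sigma,\rho,z)$ with $(\sigma,\rho)\in Q^\circ$,
$\rho(a)$ regular semisimple, and $z$ centralizing $\rho(a)$. They form
an irreducible variety, which is nonempty because $Q$ contains the
diagonal. The closure of its image under
$(\sigma,\rho,z)\mapsto(\sigma,z\cdot\rho)$ is another subvariety of the
same kind. It contains $Q$, so it equals $Q$. The same applies to $b$ and
to conjugation. Thus $\LL$, acting on the second factor, preserves the
ideal of $Q$.

Extend this ideal to $\C[\RR]\otimes\C(\RR)$. It becomes a
$\C(\RR)$-linear subspace stable under a set of derivations whose field
of constants is $\C$. Such a subspace is spanned by elements of
$\C[\RR]\otimes1$: the derivations kill the coefficients of a minimal
relation, normalized to have one coefficient equal to $1$. These spanning
elements vanish on the diagonal, so they are zero. Therefore
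$Q=\RR\times\RR$ and $\delta=d$.

The locus in $\RR^\circ$ where $\LL$ does not span is now a proper
subvariety. It is invariant, and so is each of its components. Hence it
has no component of codimension one.
\end{proof}

\section{Other Lie groups}

A simply connected compact group is a product $K=\prod K_j$ of simple
ones, and then $X_K=\prod X_{K_j}$. Lemma~\ref{lem:rot} was proved in
this generality. A class function of $K_j$ gives a twist flow which moves
only the $j$-th factor. So an invariant function is locally constant on
the product of the connected conull open sets found in \S1. The converse
direction is unchanged. This completes the proof of the Theorem. \qed

\medskip

If $K$ is semisimple but not simply connected, the component of the
trivial representation is an equivariant quotient of $X_{\widetilde K}$.
So the same subgroups are ergodic on that component. We have not treated
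the other components. Semisimplicity is needed: for $K=\mathsf U(1)$, two
Dehn twists fix a nonzero class in $H_1(S;\Z)$, and with it a nonconstant
function.

\begin{proof}[Proof of the Corollary]
In (1), a multicurve preserved by a nonzero power of a Dehn twist is
disjoint from the twisting curve. No multicurve is disjoint from two
curves which fill. In (2), the Veech group is a nonuniform
lattice~\cite{Ve}. Its hyperbolic elements give pseudo-Anosov classes,
and its parabolic elements have powers which are multitwists. In (3), a
power of the local monodromy at the degenerate fiber is a multitwist. The
family is not isotrivial, so its monodromy group preserves no
multicurve~\cite{Sh}. The Theorem gives ergodicity in each case.

Applied to $K\times K$, it gives ergodicity on $X_K\times X_K$, which is
weak-mixing. Finally, almost every orbit of an ergodic group is dense in
the support of the measure. That support contains the image of
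$\RR_K^\circ$, which is Zariski dense in $\RR/\!/G$.
\end{proof}

\end{document}
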